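# Droplet motion in the long-range Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics of the Ising model on $\mathbb Z^n$, $n\ge2$, with couplings that decay like $|z|^{-n-2s}$. For $s\in(0,\frac12)$ and a Kac scaling of the couplings, we prove that interfaces converge to the level set flow by fractional mean curvature. This holds for all times, below the mean-field critical temperature, on scales polynomially larger than the Kac length. At zero temperature and without Kac scaling, we find the lifetime of a droplet of radius $L$ up to constants, for all $n$ and all $s>0$. In the plane it is $L^{4/3}$ for $s>\frac12$, as simulations predicted, but $L^{(1+2s)/(1+s)}$ for $s<\frac12$. The same barrier gives the sharp order for the number of convex layers of the integer grid.

## 1. Introduction

We consider spins $\sigma_i=\pm1$, $i\in\mathbb Z^n$, $n\ge2$, subject to the local fields
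$$h_i=\sum_{z\ne0}J_z\,\sigma_{i+z},\qquad J_z=J_{-z}\asymp|z|^{-n-2s},\quad s>0. \tag{1.1}$$
Each site carries an independent Poisson clock of rate one. When the clock at $i$ rings, $\sigma_i$ is reset to $\pm1$ with probability $\frac12(1\pm\tanh\beta h_i)$. This is the Glauber dynamics of the long-range Ising model at inverse temperature $\beta$.

A droplet of one phase surrounded by the other should shrink and disappear. Bray and Rutenberg [4] predicted that structures of size $L$ evolve on the time scale $L^{1+2s}$ if $s<\frac12$, and $L^2$ if $s>\frac12$. The first is the scaling of motion by fractional mean curvature. At zero temperature, simulations in the plane [1, 6] gave instead the exponent $\frac43$, which was proposed to be independent of $s$.

We derive fractional mean curvature flow from the spin dynamics in a Kac limit, and we compute the zero temperature exponent for a single droplet.

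### 1.1. Setting of the problem and main results

First let $s\in(0,\frac12)$ and $\beta>1$. Put $F(r)=\tanh(\beta r)$, and let $m$ be the positive solution of $m=F(m)$. Given a small Kac parameter $\gamma>0$, set
$$J_z=\gamma^nJ(\gamma z),\qquad J(z)=c_J(1+|z|^2)^{-\frac{n+2s}2},\qquad\int_{\mathbb R^n}J=1.$$
We observe the system on the length scale $(\varepsilon\gamma)^{-1}$ through the local magnetization
$$M^\varepsilon(t,x)=\gamma^n\sum_{k\in\mathbb Z^n}J\Big(\frac x\varepsilon-\gamma k\Big)\,\sigma_k\big(\varepsilon^{-1-2s}t\big).$$

Let $\Omega_0\subset\mathbb R^n$ be open, and let $u_0=\min\{1,\operatorname{dist}(\cdot,\Omega_0^c)\}-\min\{1,\operatorname{dist}(\cdot,\Omega_0)\}$. Let $u$ be the viscosity solution of
$$\partial_tu=c_0|\nabla u|\,\kappa[x,u],\qquad u(0,\cdot)=u_0. \tag{1.2}$$
The fractional mean curvature $\kappa$ is recalled in Section 2, and $c_0>0$ is given in (5.3).

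**Theorem 1.1.** *Let $s\in(0,\frac12)$ and $\beta>1$. Let $\gamma=\gamma(\varepsilon)$ satisfy*
$$\gamma^n|\log\varepsilon|=o(\varepsilon^{4s})\qquad\text{as }\varepsilon\to0. \tag{1.3}$$
*Suppose that, for all compact sets $K^+\subset\Omega_0$ and $K^-\subset\mathbb R^n\setminus\overline{\Omega}_0$, the initial configurations satisfy*
$$\liminf_{\varepsilon\to0}\inf_{K^+}M^\varepsilon(0,\cdot)>0>\limsup_{\varepsilon\to0}\sup_{K^-}M^\varepsilon(0,\cdot).$$
*Then, for every compact $K\subset\{(t,x):t>0,\ \pm u(t,x)>0\}$,*
$$\sup_K|M^\varepsilon\mp m|\to0\qquad\text{in probability.}$$

For example, one may start with plus spins in the rescaled set $\Omega_0$ and minus spins outside. No regularity of $\Omega_0$ or of the flow is needed. Condition (1.3) allows droplets of any radius $L$ with $\gamma^{-1}\ll L\le\gamma^{-a}$, where $a<1+\frac n{4s}$. Such a droplet evolves on the Bray–Rutenberg time scale $(\gamma L)^{1+2s}$.

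Now let $\beta=\infty$, and let $(J_z)$ be any fixed couplings as in (1.1), with $s>0$ arbitrary. An updated spin takes the sign of its field, and ties are broken by a coin toss. Start with plus spins on $B_L=\{|x|<L\}$ and minus spins outside. Let $T_L$ be the time at which the last plus spin disappears. Define
$$\ell_L=\begin{cases}L^{2s/(n+2s)}&\text{if }s<\frac12,\\ (L/\log L)^{1/(n+1)}&\text{if }s=\frac12,\\ L^{1/(n+1)}&\text{if }s>\frac12.\end{cases}$$

**Theorem 1.2.** *There are $c,C>0$ such that, for all large $L$,*
$$\mathbb P\big(cL\,\ell_L^{\,n-1}\le T_L\le CL\,\ell_L^{\,n-1}\big)\ge1-e^{-L}.$$

Thus the lifetime exponent is $\frac{n(1+2s)}{n+2s}$ for $s<\frac12$ and $\frac{2n}{n+1}$ for $s>\frac12$. For planar droplets, the exponent $\frac43$ is therefore correct when $s>\frac12$, has a logarithmic correction when $s=\frac12$, and is wrong when $s<\frac12$.

The *layer number* of a finite set is the number of steps needed to exhaust it when each step deletes all vertices of the convex hull.

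**Corollary 1.3.** *Every subset of $\mathbb Z^n\cap B_L$, $L\ge1$, has layer number at most $C_nL^{2n/(n+1)}$.*

### 1.2. Strategies and prior work

For compactly supported Kac potentials, interfaces move by classical mean curvature. De Masi, Orlandi, Presutti and Triolo [8] proved this on logarithmic scales. Katsoulakis and Souganidis [15] proved it past singularities, with $\varepsilon$ as small as a certain power of $\gamma$.

Fractional mean curvature flow has been obtained from deterministic models. Caffarelli and Souganidis [5] obtained it from a threshold scheme. Hasani and Patrizi [11] obtained it from the fractional Allen–Cahn equation, completing work of Imbert and Souganidis [14]; see [12] for several fronts. Ground states of long-range Ising models were related to nonlocal minimal surfaces in [7]. We know of no earlier derivation of the flow from a spin dynamics.

The key idea in the proof of Theorem 1.1 comes from [11], and has three parts:

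- The nonlocal operator on a curved layer is compared with the same operator on a flat layer. The difference converges to the fractional mean curvature (see also [18]).
- This difference is absorbed by a corrector, which is a slow amplitude times one fixed profile that does not vanish at infinity.
- The barrier is pushed down further away from the front.

We apply this construction to an integral equation that the random field $M^\varepsilon$ satisfies pathwise, up to an error smaller than the curvature force. Our amplitude is independent of $\varepsilon$, so the derivative estimates of [11] are not needed. The passage from barriers to the level set flow follows Barles and Souganidis [3] and Imbert [13].

At zero temperature with nearest neighbour couplings, the lifetime is of order $L^2$ in the plane [17]. It is at most $L^2$ times a power of $\log L$ in every dimension [16]. We know of no earlier rigorous estimates for the couplings (1.1).

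The proof of Theorem 1.2 follows the same plan of isolating the curvature term and correcting a curved barrier. A flat front is now held in place by short lattice vectors almost tangent to it, which we find with Minkowski's theorem. The corrector is a sum of segments that keeps the normals of the barrier away from these resonances.

For the grid $\{1,\dots,L\}^n$, Har-Peled and Lidický [10] found the layer number $\asymp L^{4/3}$ when $n=2$. The lower bound $cL^{2n/(n+1)}$ in all dimensions is in [2], and Corollary 1.3 matches it. The best earlier upper bound known to us for $n\ge3$ is $O(L^2)$ [9].

### 1.3. Future directions

Theorem 1.1 requires $\gamma\to0$, and we do not treat a fixed interaction at positive temperature. Theorem 1.2 gives the order of the lifetime but no limit shape. Neither theorem describes coarsening from a disordered initial state.

### 1.4. Organization of the paper

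Section 2 recalls the level set flow, and Section 3 gives the heuristics. Sections 4 and 5 contain the preliminary results, and Section 6 constructs the barriers. The main results are proved in Sections 7 and 8. Three technical proofs are postponed to Sections 9–11.

### 1.5. Notations

Constants $c,C>0$ are independent of $\varepsilon$, $\gamma$ and $L$. We write $J^\varepsilon=\varepsilon^{-n}J(\cdot/\varepsilon)$ and
$$j(\xi)=\int_{\mathbb R^{n-1}}J(z',\xi)\,dz'=c\,(1+\xi^2)^{-\frac{1+2s}2}.$$
A dot denotes the derivative in $\xi$. The space $C_0(\mathbb R)$ consists of the continuous functions vanishing at infinity. The symbol $\liminf_*$ denotes the lower limit as $\varepsilon\to0$ and $(t',x')\to(t,x)$ together. Finally,
$$\mathcal J_\varepsilon[v]=\varepsilon^{1+2s}\partial_tv+v-J^\varepsilon*F(v).$$

## 2. Motion by fractional mean curvature

Let $s<\frac12$. For smooth $\varphi$ with $\nabla\varphi(x)\neq0$, set
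$$\kappa[x,\varphi]=\int_{\mathbb R^n}\Big(\mathbf 1_{\{\varphi(x+z)>\varphi(x)\}}-\mathbf 1_{\{\nabla\varphi(x)\cdot z>0\}}\Big)\frac{dz}{|z|^{n+2s}}.$$
Near the origin the integrand is supported in $\{|\nabla\varphi(x)\cdot z|\le C|z|^2\}$, so the integral converges absolutely. If the superlevel set is a ball of radius $r$, then $\kappa=-\omega_*r^{-2s}$ for a constant $\omega_*>0$.

A bounded lower semicontinuous function $w$ is a *supersolution* of the equation in (1.2) if the following holds. Whenever $\varphi$ is smooth, $\varphi\le w$, and $\varphi=w$ at a point with $t>0$, we have at that point
$$\partial_t\varphi\ge c_0|\nabla\varphi|\,\kappa[x,\varphi]\quad\text{if }\nabla\varphi\ne0,\qquad\qquad\partial_t\varphi\ge0\quad\text{if }\nabla\varphi=0.$$
A continuous function $w$ is a *solution* if both $w$ and $-w$ are supersolutions.

**Proposition 2.1** (Imbert [13]). *For bounded Lipschitz $u_0$, problem (1.2) has a unique bounded uniformly continuous solution $u$. If $\Psi$ is Lipschitz and nondecreasing, then $\Psi(u)$ is the solution with datum $\Psi(u_0)$. Every supersolution $w$ with $w(0,\cdot)\ge u_0$ satisfies $w\ge u$.*

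We will use smooth families $(O_t)_{t\in[t_1,t_2]}$ of bounded open sets with smooth boundary. Let $\tilde d$ be the signed distance to $\partial O_t$, positive inside, and suppose it is smooth where $|\tilde d|<3\rho$. We put $d=\zeta(\tilde d)$, where $\zeta$ is smooth, odd and nondecreasing, is the identity on $[-\rho,\rho]$, and is constant on $[2\rho,\infty)$. Then $d$ and its derivatives are bounded, and $|\nabla d|=1$ where $|d|<\rho$.

## 3. Heuristics

This section is not used in the proofs.

### 3.1. Derivation of the fractional mean curvature equation

The magnetization solves $\mathcal J_\varepsilon[M^\varepsilon]=0$ up to fluctuations of size $\gamma^{n/2}$. Let $\phi$ be the flat stationary layer. Inserting $\phi(d/\varepsilon)$ in the equation leaves the error $\varepsilon^{2s}(\dot\phi\,\partial_td-a_\varepsilon)$, where $a_\varepsilon$ is close to a multiple of $\kappa$ near the front.

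Add the term $\varepsilon^{2s}A(t,x)\psi(d/\varepsilon)$, where the linearized operator maps $\psi$ to $1-\theta\dot\phi$. The error becomes
$$\varepsilon^{2s}\big[\dot\phi\,(\partial_td-\theta A)+A-a_\varepsilon\big].$$
It vanishes when $A=a_\varepsilon$ and $\partial_td=\theta a_\varepsilon$. Condition (1.3) makes the fluctuations smaller than this force.

### 3.2. Derivation of the zero temperature exponent

Consider a flat front with a typical normal $\nu$. A plus spin at depth $\delta$ is held by the pairs of neighbours $\pm z$ with $|\nu\cdot z|\le\delta$, since all other pairs cancel. The shortest such $z$ has length $\ell\approx\delta^{-1/(n-1)}$.

For $s<\frac12$, the spin flips when the coupling $\ell^{-n-2s}$ is weaker than the curvature force $L^{-2s}$. For $s>\frac12$, it flips when the pair leaves the curved droplet, that is, when $\ell^2/L\ge\delta$. In both cases the threshold is $\ell\approx\ell_L$, and the front moves at speed $\delta\approx\ell_L^{1-n}$.

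## 4. Preliminary results on the dynamics

The first lemma reduces Theorem 1.1 to a deterministic statement. It is proved in Section 9.

**Lemma 4.1.** *Assume (1.3). There are numbers $\omega_\varepsilon\to0$, events $\mathcal G_\varepsilon$ with $\mathbb P(\mathcal G_\varepsilon)\to1$, and random Lipschitz functions $g^\varepsilon$ with $|g^\varepsilon|\le2$ and $g^\varepsilon(0,\cdot)=M^\varepsilon(0,\cdot)$, such that on $\mathcal G_\varepsilon$*
$$|g^\varepsilon-M^\varepsilon|+|\mathcal J_\varepsilon[g^\varepsilon]|\le\omega_\varepsilon\varepsilon^{2s}\qquad\text{for }t+|x|\le\tfrac1{2\varepsilon}.$$

Relations involving $\partial_tg^\varepsilon$ are meant for every $x$ and almost every $t$. We call a sequence of Lipschitz functions $g^\varepsilon$ an *approximate solution* if $|g^\varepsilon|\le2$ and $\mathcal J_\varepsilon[g^\varepsilon]=o(\varepsilon^{2s})$ uniformly on bounded sets. In that case $-g^\varepsilon$ is also an approximate solution.

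The next lemma describes the fast relaxation to the two phases. It is proved in Section 10.

**Lemma 4.2.** *Let $g^\varepsilon$ be an approximate solution, and put $t_\varepsilon=\varepsilon^{1+2s}|\log\varepsilon|^2$. Let $\eta\in(0,m)$, $r\in(0,1)$, and let $K\subset[0,\infty)\times\mathbb R^n$ be bounded. There is $C$ such that, for small $\varepsilon$ and all $(t,x)\in K$:*

1. *$g^\varepsilon(t+t_\varepsilon,x)\ge-m-C\varepsilon^{2s}$;*
2. *if $g^\varepsilon(t,\cdot)\ge\eta$ on $B(x,r)$, then $g^\varepsilon(t+t_\varepsilon,x)\ge m-C\varepsilon^{2s}$.*

At zero temperature we need to count lattice points in thin slabs.

**Lemma 4.3.** *Let $r\ge1$, $\nu\in\mathbb R^n$ and $0<\delta\le|\nu|$. Suppose that no $z\in\mathbb Z^n\setminus\{0\}$ satisfies both $|z|<r$ and $|\nu\cdot z|<\delta$. Then*
$$\#\{z\in\mathbb Z^n:|z|\le R,\ |\nu\cdot z|\le H\}\le C\Big(1+\frac Rr\Big)^{n-1}\Big(1+\frac H\delta\Big), \tag{4.1}$$
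$$\sum_{z\ne0}\min\Big\{1,\Big(\frac r{|z|}\Big)^{n+2s}\Big\}e^{-|\nu\cdot z|/(2\delta)}\le C, \tag{4.2}$$
*where $C$ depends only on $n$ and $s$.*

*Proof.* The lattice translates of $\{|y|<r/2,\ |\nu\cdot y|<\delta/2\}$ are disjoint. Each has volume at least $cr^{n-1}\delta/|\nu|$, because $\delta/|\nu|\le r$. The translates centred at the points in (4.1) lie in a set of volume at most $C(R+r)^{n-1}(H+\delta)/|\nu|$. This proves (4.1).

Grouping the terms by the sizes of $|z|/r$ and $|\nu\cdot z|/\delta$, we bound the sum in (4.2) by
$$C\sum_{i,k\ge0}2^{-i(n+2s)}2^{i(n-1)}(1+k)e^{-k/2}<\infty.\qquad\square$$

## 5. The phase transition, the corrector, and the auxiliary function

In this section $s<\frac12$ and $\beta>1$. Since $F$ is strictly concave on $(0,\infty)$, we have $p_\infty:=F'(m)<1$.

### 5.1. The phase transition $\phi$

**Lemma 5.1.** *There is a smooth odd function $\phi$ with bounded derivatives such that*
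$$\phi=j*F(\phi),\qquad\dot\phi>0,\qquad\phi(\pm\infty)=\pm m. \tag{5.1}$$
*Moreover $\dot\phi\in L^1\cap C_0(\mathbb R)$, and*
$$c(1+\xi)^{-2s}\le m-\phi(\xi)\le C(1+\xi)^{-2s}\qquad\text{for }\xi\ge0. \tag{5.2}$$

*Proof.* For odd $f$,
$$j*f(\xi)=\int_0^\infty\big(j(\xi-y)-j(\xi+y)\big)f(y)\,dy,$$
and this kernel is positive for $\xi>0$. So the map $f\mapsto j*F(f)$ preserves the order of odd functions on $(0,\infty)$. It also preserves monotonicity. Its iterates starting from $m\operatorname{sgn}\xi$ decrease on $(0,\infty)$ to an odd nondecreasing fixed point $\phi$.

To see that $\phi\neq0$, fix $\beta'\in(1,\beta)$ and let $f=\eta\max\{-1,\min\{\xi/R,1\}\}$. On $(0,\infty)$ the function $j*f$ is nondecreasing, and it is concave because its second derivative is $\frac\eta R(j(\xi+R)-j(\xi-R))$. Also $j*f(0)=0$, and $j*f(R)\to\eta$ as $R\to\infty$. Hence $j*f\ge f/\beta'$ on $(0,\infty)$ for large $R$.

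For small $\eta$ it follows that $j*F(f)\ge\beta'\,j*f\ge f$ on $(0,\infty)$. Therefore $\phi\ge f$ there. The limit $\phi(\infty)$ is then a positive fixed point of $F$, so it equals $m$. Smoothness and $\dot\phi>0$ follow from the equation. Since $\dot\phi$ is integrable and Lipschitz, it tends to zero at infinity.

Put $e=m-\phi=j*(m-F(\phi))$. Then $e(\xi)\ge m\int_\xi^\infty j$, which is the lower bound in (5.2). For the upper bound, choose $p'\in(p_\infty,1)$ and $a\in(0,1)$ with $p'a^{-2s}<1$. For large $\xi$, splitting the convolution at the point $a\xi$ gives
$$e(\xi)\le p'e(a\xi)+C\xi^{-2s}.$$
Thus $S(X)=\sup_{0\le\xi\le X}\xi^{2s}e(\xi)$ satisfies $S\le p'a^{-2s}S+C$, and so it is bounded. $\square$

We define
$$p=F'(\phi),\qquad\theta=\frac{2m}{\int p\,\dot\phi^2},\qquad c_0=2mc_J\theta. \tag{5.3}$$

### 5.2. The auxiliary function $a_\varepsilon$

For $d$ as in Section 2, let
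$$a_\varepsilon=\varepsilon^{-2s}\Big[J^\varepsilon*F\big(\phi(d/\varepsilon)\big)-\phi(d/\varepsilon)\Big].$$
This is the counterpart of the auxiliary function of [11]. The following lemma is proved in Section 11.

**Lemma 5.2.**

1. *$|a_\varepsilon|\le C$ on $[t_1,t_2]\times\mathbb R^n$.*
2. *If $\varepsilon\to0$ and $(t,x)\to(t_0,x_0)$ with $x_0\in\partial O_{t_0}$, then $a_\varepsilon(t,x)\to2mc_J\,\kappa[x_0,d(t_0,\cdot)]$.*
3. *Let $A(t,x)$ and $f(\xi)$ be bounded and Lipschitz, and suppose $f$ has the same limit at $\pm\infty$. Then $J^\varepsilon*\big(Af(d/\varepsilon)\big)=A\,(j*f)(d/\varepsilon)+o(1)$ uniformly.*

### 5.3. The corrector $\psi$

Let $\mathcal L\psi=\psi-j*(p\psi)$. Differentiating (5.1) gives $\mathcal L\dot\phi=0$. By Fubini's theorem,
$$\int p\,\dot\phi\,\mathcal Lf=0\qquad\text{for every bounded }f. \tag{5.4}$$

**Lemma 5.3.** *There is a Lipschitz function $\psi$ with $c\le\psi\le C$ such that*
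$$\mathcal L\psi=1-\theta\dot\phi,\qquad\psi(\pm\infty)=\psi_\infty:=\frac1{1-p_\infty}.$$

*Proof.* On $C_0(\mathbb R)$, the operator $f\mapsto f-p_\infty\,j*f$ is invertible. The operator $f\mapsto j*((p-p_\infty)f)$ is compact, by the Arzelà–Ascoli theorem. So $\mathcal L$ is Fredholm of index zero.

Let $\mathcal Lq=0$ with $q\in C_0(\mathbb R)$. If $q$ changed sign, we would have $\mathcal L|q|<0$ everywhere, contrary to (5.4). So $q$ has one sign. Since $j>0$, it vanishes identically if it vanishes at one point. Applying this to $q-q(0)\dot\phi/\dot\phi(0)$ shows that the kernel is spanned by $\dot\phi$. By (5.4), the range of $\mathcal L$ is therefore $\{f\in C_0(\mathbb R):\int p\dot\phi f=0\}$.

The function
$$f=1-\theta\dot\phi-\mathcal L\psi_\infty=\psi_\infty\,j*(p-p_\infty)-\theta\dot\phi$$
belongs to $C_0(\mathbb R)$. It lies in the range, by (5.3), (5.4) and $\int p\dot\phi=2m$. Choose $\tilde\psi\in C_0(\mathbb R)$ with $\mathcal L\tilde\psi=f$, and let $\psi=\psi_\infty+\tilde\psi+N\dot\phi$. For large $N$ this function is bounded below by a positive constant. It is Lipschitz because $\psi=j*(p\psi)+1-\theta\dot\phi$. $\square$

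## 6. Constructions of barriers

### 6.1. Subsolutions at positive temperature

Let $U$ be a bounded open set, and assume that
$$\partial_td<c_0\,\kappa[x,d(t,\cdot)]\qquad\text{for }t\in[t_1,t_2],\ x\in\partial O_t\cap\overline U. \tag{6.1}$$
For $\Lambda>0$ we define
$$v^\varepsilon=\phi(d/\varepsilon)+\varepsilon^{2s}A\,\psi(d/\varepsilon),\qquad A=\theta^{-1}\partial_td-\Lambda d^2.$$

**Lemma 6.1.** *There is $c_1>0$ with the following property. Given $C_1,\rho_1>0$, if $\Lambda$ is large and then $\varepsilon$ is small,*
$$\mathcal J_\varepsilon[v^\varepsilon]\le-c_1\varepsilon^{2s}\qquad\text{in }[t_1,t_2]\times U, \tag{6.2}$$
$$v^\varepsilon\le m-C_1\varepsilon^{2s}\ \text{ everywhere},\qquad v^\varepsilon\le-m-C_1\varepsilon^{2s}\ \text{ where }d\le-\rho_1. \tag{6.3}$$

*Proof.* Fix $\Lambda$, and evaluate all profiles at $d/\varepsilon$. We have
$$\varepsilon^{1+2s}\partial_tv^\varepsilon=\varepsilon^{2s}\dot\phi\,\partial_td+O(\varepsilon^{4s}),\qquad F(v^\varepsilon)=F(\phi)+\varepsilon^{2s}Ap\psi+O(\varepsilon^{4s}).$$
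Lemma 5.2(3) with $f=p\psi$, together with Lemma 5.3, gives
$$\varepsilon^{-2s}\mathcal J_\varepsilon[v^\varepsilon]=\dot\phi\,\partial_td+A\,\mathcal L\psi-a_\varepsilon+o(1)=\theta\Lambda d^2\dot\phi+A-a_\varepsilon+o(1).$$
The term $d^2\dot\phi(d/\varepsilon)$ tends to zero uniformly, since $d$ is bounded and $\dot\phi\in C_0(\mathbb R)$.

By (6.1), Lemma 5.2(2) and compactness, there are $c_1,\rho_0>0$ such that
$$\theta^{-1}\partial_td-a_\varepsilon\le-2c_1\qquad\text{when }x\in\overline U,\ |d|\le\rho_0\text{ and }\varepsilon\text{ is small}.$$
Where $|d|\ge\rho_0$, Lemma 5.2(1) gives $A-a_\varepsilon\le C-\Lambda\rho_0^2\le-2c_1$ for large $\Lambda$. This proves (6.2).

Since $c\le\psi\le C$, we have $v^\varepsilon\le\phi+\varepsilon^{2s}(C-c\Lambda d^2)$, with constants independent of $\Lambda$. By (5.2),
$$m-v^\varepsilon\ge\varepsilon^{2s}\big[c(\varepsilon+|d|)^{-2s}+c\Lambda d^2-C\big]\qquad\text{everywhere},$$
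$$m+v^\varepsilon\le\varepsilon^{2s}\big[C\rho_1^{-2s}+C-c\Lambda\rho_1^2\big]\qquad\text{where }d\le-\rho_1.$$
For large $\Lambda$ and small $\varepsilon$, these two bounds give (6.3). $\square$

Given an approximate solution $g^\varepsilon$, consider the open set
$$D=\{(t,x):t>0,\ {\liminf}_*\,g^\varepsilon(t,x)>0\}.$$

**Proposition 6.2** (Propagation). *Let $t_1\ge0$, and assume (6.1). Suppose that:*

*(a) for small $\varepsilon$, $g^\varepsilon(t_1,\cdot)$ is bounded below by a positive constant on a fixed neighbourhood of $\overline{O}_{t_1}$;*

*(b) $(t,x)\in D$ whenever $t\in[t_1,t_2]$ and $x\in\overline O_t\setminus U$.*

*Then $(t,x)\in D$ whenever $t_1<t<t_2$ and $x\in O_t$.*

*Proof.* Choose $R$ so large that $U\subset B_R$ and
$$2\int_{B_R^c}J^\varepsilon(x-y)\,dy\le\frac{c_1}2\varepsilon^{2s}\qquad\text{for }x\in U.$$
Let
$$\mathcal P=\big(\{t_1+t_\varepsilon\}\times B_R\big)\cup\big([t_1+t_\varepsilon,t_2]\times(B_R\setminus U)\big).$$
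By (a), (b) and compactness, there are $\eta,\rho_1>0$ such that, for small $\varepsilon$, we have $g^\varepsilon(t-t_\varepsilon,\cdot)\ge\eta$ on $B(x,\rho_1)$ whenever $(t,x)\in\mathcal P$ and $d(t,x)\ge-\rho_1$.

Lemma 4.2 then provides $C_1$ such that $g^\varepsilon\ge m-C_1\varepsilon^{2s}$ at these points and $g^\varepsilon\ge-m-C_1\varepsilon^{2s}$ on all of $\mathcal P$. Choose $\Lambda$ as in Lemma 6.1. By (6.3), $v^\varepsilon\le g^\varepsilon$ on $\mathcal P$.

Put $e=v^\varepsilon-g^\varepsilon$. The function $F$ is increasing, $\beta$-Lipschitz and bounded by one. So (6.2) gives, in $[t_1+t_\varepsilon,t_2]\times U$ and for small $\varepsilon$,
$$\varepsilon^{1+2s}\partial_te+e\le J^\varepsilon*\big(F(v^\varepsilon)-F(g^\varepsilon)\big)-\frac{c_1}2\varepsilon^{2s}\le\beta\sup_Ue^+(t,\cdot).$$
By Gronwall's inequality, $e\le0$ there. Since $v^\varepsilon\to m$ locally uniformly in $\{d>0\}$, the conclusion holds for $x\in U$. For $x\notin U$ it is (b). $\square$

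### 6.2. The corrected barrier at zero temperature

For $\ell\ge1$, put $\delta=\ell^{1-n}$. For $z\in\mathbb Z^n$ with $0<|z|\le\ell$, put $b_z=\delta L\,z/|z|^2$. Define
$$\Phi(x)=\max_{\varsigma_z=\pm1}\ \frac1{2L}\Big|x+\sum_{0<|z|\le\ell}\varsigma_zb_z\Big|^2 .$$

**Lemma 6.3.** *There is $C_0=C_0(n)$ such that $0\le\Phi\le C_0L$ on $B_L$. For each $x\in B_L$ there is $\nu\in\mathbb R^n$ with $\delta\le|\nu|\le C_0$ such that*
$$\Phi(x+z)\ge\Phi(x)+\nu\cdot z+\frac{|z|^2}{2L}\qquad\text{for all }z\in\mathbb R^n, \tag{6.4}$$
$$|\nu\cdot z|\ge\delta\qquad\text{for all }z\in\mathbb Z^n\text{ with }0<|z|\le\ell. \tag{6.5}$$

*Proof.* We have $\sum|b_z|\le C\delta L\ell^{n-1}=CL$. Let $(\varsigma_z)$ be optimal at $x$, and put $\nu=(x+\sum\varsigma_zb_z)/L$. This gives the upper bounds on $\Phi$ and $|\nu|$. Using the same signs at the point $x+z$ gives (6.4).

Reversing one sign cannot increase the value, so $|L\nu-2\varsigma_zb_z|\le|L\nu|$. This says $L\varsigma_z\,b_z\cdot\nu\ge|b_z|^2$, that is, $\varsigma_z\,\nu\cdot z\ge\delta$. This proves (6.5), and taking $z=e_1$ gives $|\nu|\ge\delta$. $\square$

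## 7. Proof of Theorem 1.1

Suppose the theorem fails. By Lemma 4.1, we can choose a sequence $\varepsilon\to0$ and outcomes in $\mathcal G_\varepsilon$ along which $\sup_K|M^\varepsilon\mp m|$ stays away from zero. The corresponding functions $g^\varepsilon$ form an approximate solution. It suffices to show that $g^\varepsilon\to\pm m$ locally uniformly in $\{t>0,\ \pm u>0\}$. By symmetry we treat only the plus sign.

Let $\chi=1$ on $D\cup(\{0\}\times\Omega_0)$, and let $\chi=-1$ elsewhere.

**Step 1: initialization.** Suppose that (a) holds at time $t_1$ for the ball $B(x_0,r)$. Take $O_t=B(x_0,r-Nr^{-2s}(t-t_1))$ with $N=2^{1+2s}c_0\omega_*$, up to the time when the radius is $r/2$. Take $U=B(x_0,2r)$. Then (6.1) holds and (b) is vacuous. Proposition 6.2 gives
$$\Big(t_1,\ t_1+\frac{r^{1+2s}}{2N}\Big)\times B(x_0,r/2)\subset D. \tag{7.1}$$
With $t_1=0$, this shows that $\chi$ is lower semicontinuous up to $t=0$.

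**Step 2: $\chi$ is a supersolution.** Let $\varphi$ touch $\chi$ from below at $(t_0,x_0)$, with $t_0>0$. If this point is in $D$, then $\chi$ is locally constant and the first derivatives of $\varphi$ vanish. Assume therefore that $(t_0,x_0)\notin D$. Then $\varphi(t_0,x_0)=-1$, and $\{t>0,\ \varphi>-1\}\subset D$.

Suppose first that $\nabla\varphi=0$ and $\partial_t\varphi<0$ at $(t_0,x_0)$. For small $\tau>0$, we have $\varphi(t_0-\tau,\cdot)>-1$ on the closed ball of radius $c\sqrt\tau$ about $x_0$. Since $\tau^{(1+2s)/2}\gg\tau$, (7.1) gives $(t_0,x_0)\in D$. This is a contradiction.

Suppose next that $\nabla\varphi\ne0$ and $\partial_t\varphi<c_0|\nabla\varphi|\kappa[x_0,\varphi]$ at $(t_0,x_0)$. By monotone convergence, this inequality persists for
$$\varphi_1=\varphi+1-\eta|x-x_0|^2-(t-t_0)^2$$
when $\eta>0$ is small. By Sard's theorem, we may take $\eta$ to be a regular value of $x\mapsto(\varphi(t_0,x)+1)/|x-x_0|^2$ on $\mathbb R^n\setminus\{x_0\}$. Then $0$ is a regular value of $\varphi_1(t_0,\cdot)$.

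Since $\varphi\le1$, the sets $O_t=\{\varphi_1(t,\cdot)>-\eta'\}$ are bounded. They form a smooth family for $|t-t_0|\le\tau$ if $\tau$ and $\eta'>0$ are small. By continuity of the curvature, (6.1) holds with $U=B(x_0,r)$ whenever $r,\tau,\eta'$ are small enough.

Fix $r$ and $\tau$, and then take $\eta'<\min\{\eta r^2,\tau^2\}$. With this choice, $\varphi>-1$ on $\overline O_{t_0-\tau}$ and on $\overline O_t\setminus U$. So (a) and (b) hold with $t_1=t_0-\tau$ and $t_2=t_0+\tau$. Since $x_0\in O_{t_0}$, Proposition 6.2 gives $(t_0,x_0)\in D$. This is again a contradiction.

**Step 3: conclusion.** Let $\Psi(r)=-1+\min\{r^+,2\}$. Then $\Psi(u_0)\le\chi(0,\cdot)$, so Proposition 2.1 gives $\Psi(u)\le\chi$. Hence $\{t>0,\ u>0\}\subset D$.

By Lemma 4.2(2), $g^\varepsilon\ge m-C\varepsilon^{2s}$ on compact subsets of $D$. By Lemma 4.2(1) applied to $-g^\varepsilon$, also $g^\varepsilon\le m+C\varepsilon^{2s}$ there. $\square$

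## 8. Proof of Theorem 1.2 and Corollary 1.3

Fix a site $x$. Call the unordered pair $\{z,-z\}$ *positive* if $\sigma_{x+z}=\sigma_{x-z}=1$, and *negative* if both spins are $-1$. Its *weight* is $J_z$. Then
$$h_x=2\sum_{\text{positive pairs}}J_z-2\sum_{\text{negative pairs}}J_z. \tag{8.1}$$
If all plus spins lie in $B_L$ and $x\notin B_L$, convexity shows that there are no positive pairs, so $h_x<0$. Hence the plus spins never leave $B_L$, and the dynamics is a finite Markov chain. The all-minus state is absorbing.

We will use the comparison principle for finite linear systems of differential inequalities with nonnegative off-diagonal coefficients.

### 8.1. The upper bound

Let $\ell=N\ell_L$ and $\delta=\ell^{1-n}$. The constants $N,\lambda\ge1$ are chosen below. Take $\Phi$ from Lemma 6.3. We claim that for each $x\in B_L$ there are weights $w_x(z)\ge0$ such that
$$\mathbf 1_{\{h_x\ge0\}}\le\sum_{z\neq0}w_x(z)\mathbf 1_{\{\sigma_{x+z}=1\}},\qquad\sum_{z\neq0}w_x(z)\,e^{-\lambda(\Phi(x+z)-\Phi(x))/\delta}\le\frac12. \tag{8.2}$$

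Let $\nu$ be the vector given by Lemma 6.3 at $x$. By (6.5), Lemma 4.3 applies with $r=\ell$. By (6.4), (6.5) and (4.2),
$$\sum_{0<|z|\le\ell,\ \nu\cdot z\ge0}e^{-\lambda(\Phi(x+z)-\Phi(x))/\delta}\le Ce^{-\lambda/2}. \tag{8.3}$$

**Case 1: $s>\frac12$.** Negative pairs always exist, so $h_x\ge0$ forces a positive pair. We may therefore take $w_x(z)=\mathbf 1_{\{\nu\cdot z\ge0\}}$.

Here $\ell^2/L\ge\delta$. By (6.4), a term of (8.2) with $|z|>\ell$ is at most
$$e^{-\lambda|\nu\cdot z|/\delta}\,e^{-\lambda|z|^2/(2\ell^2)}\le Ce^{-\lambda/4}\Big(\frac\ell{|z|}\Big)^{n+2s}e^{-|\nu\cdot z|/(2\delta)}.$$
By (4.2) and (8.3), the claim holds for $N=1$ and large $\lambda$.

**Case 2: $s\le\frac12$.** The curvature force comes from the symmetric set
$$\mathcal C^+=\Big\{z\in\mathbb Z^n:|z|\ge L^{3/4},\ |\nu\cdot z|\le\frac{|z|^2}{4L}\Big\}.$$
We have $\sum_{\mathcal C^+}J_z\ge c\,\ell_L^{-n-2s}$. For $s<\frac12$, this holds because $\mathcal C^+$ contains every $z$ with $|z|\ge4C_0L$, and these have total weight at least $cL^{-2s}$. For $s=\frac12$, each dyadic shell $|z|\asymp R$ with $L^{3/4}\le R\le L$ meets $\mathcal C^+$ in a slab of width at least $cR^2/L\gg1$. The shell therefore contains at least $cR^{n+1}/L$ points of $\mathcal C^+$ and contributes at least $c/L$. There are at least $c\log L$ such shells.

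Suppose that $h_x\ge0$ and that $\sigma_{x+z}=-1$ for all $z\in\mathcal C^+$. By (8.1), the positive pairs then have total weight at least $c\,\ell_L^{-n-2s}$. So the first inequality in (8.2) holds with
$$w_x(z)=\mathbf 1_{\mathcal C^+}(z)+\mathbf 1_{\{\nu\cdot z\ge0\}}\min\Big\{1,\ CN^{-n-2s}\Big(\frac\ell{|z|}\Big)^{n+2s}\Big\}.$$
On $\mathcal C^+$, (6.4) gives $\Phi(x+z)-\Phi(x)\ge|z|^2/(4L)$. The first term of $w_x$ thus contributes at most $\sum_{|z|\ge L^{3/4}}e^{-|z|^2/(4L)}$, which tends to zero as $L\to\infty$. By (8.3) and (4.2), the second term contributes at most $Ce^{-\lambda/2}+CN^{-n-2s}$. The claim follows for large $N$, $\lambda$ and $L$.

Now let $p_x(t)=\mathbb P(\sigma_x(t)=1)$, which vanishes outside $B_L$. For $x\in B_L$,
$$p_x'\le-p_x+\mathbb P(h_x\ge0)\le-p_x+\sum_zw_x(z)\,p_{x+z}.$$
By (8.2), the function $\exp\big(\lambda(C_0L-\Phi(x))/\delta-t/2\big)$ is a supersolution of this system. At $t=0$ it is at least one on $B_L$. Therefore
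$$\mathbb P(T_L>t)\le\sum_xp_x(t)\le CL^n\exp\Big(\frac{\lambda C_0L}\delta-\frac t2\Big).$$
For $t=4\lambda C_0L/\delta$ and large $L$, the right side is at most $\frac12e^{-L}$.

### 8.2. The lower bound

Now let $\ell=\eta\ell_L$ with a small constant $\eta\in(0,1)$, and let $\delta=\ell^{1-n}$. Then $\ell^{n+1}\le L$, so $R_0:=\sqrt{L\delta}\ge\ell$.

Fix $x\in B_L$ and put $\nu=x/L$. Let $z_0$ be a shortest nonzero lattice vector with $|\nu\cdot z_0|\le\delta$, and let $r=|z_0|$. Minkowski's theorem states that a symmetric convex body of volume greater than $2^n$ contains a nonzero lattice point. Since $|\nu|\le1$ and $\delta\ell^{n-1}=1$, it gives $r\le C\ell$ with $C=C(n)$. If $|\nu|\ge\delta$, then Lemma 4.3 applies with this $r$. If $|\nu|<\delta$, then $r=1$, and (4.2) holds trivially.

The curvature force is now carried by
$$\mathcal C^-=\Big\{z\in\mathbb Z^n:|z|\ge R_0,\ |\nu\cdot z|\le\frac{|z|^2}L\Big\}.$$
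We claim that, for small $\eta$ and large $L$,
$$\sum_{z\in\mathcal C^-}J_z\le\frac12J_{z_0}. \tag{8.4}$$

If $|\nu|<\delta$, this is clear because $r=1$ and $R_0\to\infty$. Otherwise, by (4.1), the shell $R\le|z|<2R$ with $R\ge R_0$ contains at most $C(R/r)^{n-1}R^2/(L\delta)$ points of $\mathcal C^-$. Summing over dyadic $R$, and using $r\le C\ell$, we obtain
$$\frac1{J_{z_0}}\sum_{\mathcal C^-}J_z\le\frac{C\ell^{1+2s}}{L\delta}\sum_{R_0\le R\le L}R^{1-2s}+C\ell^{n+2s}L^{-2s}.$$
We bound the right side in the three regimes.

- For $s<\frac12$, it is at most $C\ell^{n+2s}L^{-2s}=C\eta^{n+2s}$.
- For $s=\frac12$, it is at most $C\ell^{n+1}L^{-1}\log L=C\eta^{n+1}$.
- For $s>\frac12$, it is at most $C(\ell/R_0)^{1+2s}+C\eta^{n+2s}$, and $(\ell/R_0)^2=\eta^{n+1}$.

This proves (8.4).

Suppose that $h_x\le0$ and that the pair $\{\pm z_0\}$ is positive. By (8.1) and (8.4), the negative pairs outside $\mathcal C^-$ have total weight at least $J_{z_0}/2$. Hence
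$$\mathbf 1_{\{h_x\le0\}}\le\sum_{z\ne0}w_x(z)\mathbf 1_{\{\sigma_{x+z}=-1\}},$$
where
$$w_x(z)=\mathbf 1_{\{z=\pm z_0\}}+\mathbf 1_{\{z\notin\mathcal C^-,\ \nu\cdot z\le0\}}\min\Big\{1,\frac{2J_z}{J_{z_0}}\Big\}.$$

Put $G(x)=|x|^2/(2L)$, so that $G(x+z)-G(x)=\nu\cdot z+|z|^2/(2L)$. For $z=\pm z_0$ this increment is at most $C\delta$. For $z\notin\mathcal C^-$ with $\nu\cdot z\le0$, it is at most $\delta-\frac12|\nu\cdot z|$. By (4.2),
$$\sum_{z\ne0}w_x(z)\,e^{(G(x+z)-G(x))/\delta}\le C_*,$$
with $C_*$ independent of $x$ and $L$.

Let $q_x(t)=\mathbb P(\sigma_x(t)=-1)$. For $x\in B_L$, we have $q_x(0)=0$ and $q_x'\le\sum_zw_x(z)q_{x+z}$. The function $\exp\big((G(x)-L/2)/\delta+C_*t\big)$ is a supersolution, and it is at least one outside $B_L$. Consequently,
$$\mathbb P(T_L\le t)\le q_0(t)\le\exp\Big(-\frac L{2\delta}+C_*t\Big).$$
For $t=L/(4C_*\delta)$ and large $L$, this is at most $\frac12e^{-L}$. Theorem 1.2 is proved. $\square$

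### 8.3. Proof of Corollary 1.3

Use Lemma 6.3 with $\ell=L^{1/(n+1)}$, so that $\delta=\ell^2/L$. By (6.4) and (6.5), every lattice vector $z\ne0$ with $\nu\cdot z\ge0$ satisfies $\Phi(x+z)\ge\Phi(x)+\delta/2$.

Let $X\subset\mathbb Z^n\cap B_L$, and let $x\in X$ satisfy $\Phi(x)>\max_X\Phi-\delta/2$. Every other point $x+z$ of $X$ must then have $\nu\cdot z<0$. So $x$ is a vertex of the convex hull of $X$.

Each step therefore lowers $\max_X\Phi$ by at least $\delta/2$. The number of steps is at most $1+2C_0L/\delta=1+2C_0L^{2n/(n+1)}$. $\square$

## 9. Proof of Lemma 4.1

We use the variables $\tau=\varepsilon^{-1-2s}t$ and $X=x/\varepsilon$, and drop the superscript $\varepsilon$. Since $|D^kJ|\le C_kJ$, every $X$-derivative of $M$ is bounded, uniformly over configurations. Also $h_k=M(\tau,\gamma k)+O(\gamma^n)$.

Poisson summation gives
$$\Big|\gamma^n\sum_kf(\gamma k)-\int f\Big|\le C\gamma^{n+1}\|D^{n+1}f\|_{L^1}.$$
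Applying this to $f=J(X-\cdot)F(M)$, we get
$$Q(\tau,X):=\gamma^n\sum_kJ(X-\gamma k)F(h_k)=J*F(M)+O(\gamma^n). \tag{9.1}$$

Let $g$ solve $\partial_\tau g=Q-g$ with $g(0,\cdot)=M(0,\cdot)$. For small $\gamma$ we have $|g|\le2$, and $g$ is Lipschitz in $(\tau,X)$ with a uniform constant.

The generator of the dynamics maps $\sigma_k$ to $F(h_k)-\sigma_k$. Hence $Z=M-M(0,\cdot)-\int_0^\tau(Q-M)$ is a martingale for each $X$, and
$$M(\tau,X)-g(\tau,X)=\int_0^\tau e^{-(\tau-\tau')}\,dZ(\tau',X). \tag{9.2}$$

Site $k$ causes jumps of $Z$ of size at most $2\gamma^nJ(X-\gamma k)$, at rate at most one. The squares of these sizes sum to at most $C\gamma^n$. Therefore $\exp(aZ-Ca^2\gamma^n\tau)$ is a supermartingale for $|a|\le\gamma^{-n}$. The maximal inequality gives, for $0<\lambda\le1$ and integers $i\ge0$,
$$\mathbb P\Big(\sup_{i\le\tau\le i+1}|Z(\tau,X)-Z(i,X)|\ge\lambda\Big)\le2e^{-c\lambda^2\gamma^{-n}}. \tag{9.3}$$

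Take $\lambda=\omega\varepsilon^{2s}$, where
$$\omega=\varepsilon+\big(\gamma^n|\log\varepsilon|\,\varepsilon^{-4s}\big)^{1/4}.$$
By (1.3), $\omega\to0$. Moreover $\lambda^2\gamma^{-n}\ge\omega^{-2}|\log\varepsilon|$.

Let $\mathcal G_\varepsilon$ be the event that the supremum in (9.3) is less than $\lambda$ for all $i\le\varepsilon^{-3}$ and all $X\in\lambda\mathbb Z^n$ with $|X|\le2\varepsilon^{-2}$. There are at most $\varepsilon^{-C}$ such pairs $(i,X)$, so $\mathbb P(\mathcal G_\varepsilon)\to1$.

On $\mathcal G_\varepsilon$, integrate (9.2) by parts on each unit time interval and sum the exponential weights. This gives $|M-g|\le C\lambda$ at the grid points. Since $M-g$ is Lipschitz in $X$, the same bound holds for all $|X|\le\varepsilon^{-2}$ and $\tau\le\varepsilon^{-3}$.

For $|X|\le\frac12\varepsilon^{-2}$, (9.1) now yields
$$|\mathcal J_\varepsilon[g]|=|Q-J*F(g)|\le C\gamma^n+C\lambda+2\int_{|z|>\varepsilon^{-2}/2}J\le C(\gamma^n+\lambda+\varepsilon^{4s}).$$
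The right side is $o(\varepsilon^{2s})$. $\square$

## 10. Proof of Lemma 4.2

We measure time by $\tau=\varepsilon^{-1-2s}(t'-t)$, where $t'\ge t$ is the running time. For $y\in[-2,2]$, let $Y_y$ solve $Y'=F(Y)-Y$ with $Y(0)=y$.

**Step 1: a bounded time interval.** Suppose $g^\varepsilon\ge y$ on $B=B(x,\varrho)$ at time $\tau_0$, with $\varrho\le1$. We claim that, for $0<l<\varrho$,
$$g^\varepsilon\ge Y_y(T)-C_T(\varepsilon/l)^{2s}\qquad\text{on }B(x,\varrho-l)\text{ at time }\tau_0+T. \tag{10.1}$$

Let $w=\min\{1,(\varepsilon/\operatorname{dist}(\cdot,B^c))^{2s}\}$, with $w=1$ outside $B$. Splitting the convolution at half the distance to $B^c$ shows that $J^\varepsilon*w\le Cw$. Moreover $w\ge\varepsilon^{2s}$, so $|\mathcal J_\varepsilon[g^\varepsilon]|\le w$ in $B$ for small $\varepsilon$.

The function $e=(Y_y(\tau-\tau_0)-g^\varepsilon)^+$ satisfies $e\le4w$ outside $B$. Inside $B$ it satisfies
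$$e(\tau)\le\int_{\tau_0}^\tau(\beta J^\varepsilon*e+w).$$
So $S=\sup(e/w)$ obeys $S(\tau)\le4+C\int_{\tau_0}^\tau(S+1)$. Gronwall's inequality gives (10.1).

**Step 2: iteration.** The equilibria $\pm m$ are exponentially stable. So there is $T_0$ such that, for $T\ge T_0$,
$$m-Y_y(T)\le\tfrac12(m-y)\quad\text{if }\tfrac\eta2\le y\le m,$$
$$-m-Y_y(T)\le\tfrac12(-m-y)\quad\text{if }-2\le y\le-m.$$
Choose $T\in[T_0,2T_0]$ so that $k=|\log\varepsilon|^2/T$ is an integer. Apply (10.1) $k$ times, starting from $B(x,r)$, and use $l_i=r/(2(k-i+1)^2)$ at step $i$. Note that $\sum l_i<r$.

For part (2), set $e_0=m-\eta$ and
$$e_i=\tfrac12e_{i-1}+C\varepsilon^{2s}(k-i+1)^{4s}.$$
The last term is $o(1)$ uniformly in $i$, so $m-e_i\ge\eta/2$ throughout. By induction, $g^\varepsilon\ge m-e_i$ on the $i$-th ball at time $iT$. Finally,
$$e_k\le2^{-k}+C\varepsilon^{2s}\sum_{i\ge0}2^{-i}(i+1)^{4s}\le C\varepsilon^{2s}.$$
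Part (1) follows from the same iteration with $-m$ in place of $m$, starting from $y=-2$. $\square$

## 11. Proof of Lemma 5.2

Let $\Theta=F(\phi)$, which increases from $-m$ to $m$. We omit the time variable.

Suppose first that $|d(x)|\ge\rho$. Then $d(x+z)$ has the sign of $d(x)$, and modulus at least $\rho/2$, for $|z|\le c$. By (5.2), both $J^\varepsilon*\Theta(d/\varepsilon)$ and $\phi(d/\varepsilon)$ equal $m\operatorname{sgn}d(x)+O(\varepsilon^{2s})$ at $x$. So $|a_\varepsilon(x)|\le C$.

Suppose now that $|d(x)|<\rho$. Since $|\nabla d(x)|=1$ and $J$ is radial, (5.1) gives
$$a_\varepsilon(x)=c_J\int_{\mathbb R^n}\frac{I(z)\,dz}{(\varepsilon^2+|z|^2)^{\frac{n+2s}2}},\qquad I(z)=\Theta\Big(\frac{d(x+z)}\varepsilon\Big)-\Theta\Big(\frac{d(x)+\nabla d(x)\cdot z}\varepsilon\Big).$$
Choose coordinates with $\nabla d(x)=e_n$. For $|z|\le R$, Taylor's formula and the monotonicity of $\Theta$ give
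$$|I(z)|\le\Theta\Big(\frac{d(x)+z_n+CR^2}\varepsilon\Big)-\Theta\Big(\frac{d(x)+z_n-CR^2}\varepsilon\Big).$$
The integral of the right side over $z_n\in\mathbb R$ is $4mCR^2$. Hence $\int_{B_R}|I|\le CR^{n+1}$.

Summing over dyadic shells, the region $|z|\le R$ contributes at most $CR^{1-2s}$ to $a_\varepsilon$. The region $|z|\ge R'$ contributes at most $C(R')^{-2s}$, because $I$ is bounded. This proves (1).

In the limit described in (2), for almost every $z$,
$$I(z)\to2m\big(\mathbf 1_{\{d(t_0,x_0+z)>0\}}-\mathbf 1_{\{\nabla d(t_0,x_0)\cdot z>0\}}\big).$$
Apply dominated convergence on $R<|z|<R'$, and then let $R\to0$ and $R'\to\infty$. This proves (2).

For (3), write the convolution as $\int J(z)A(x+\varepsilon z)f(d(x+\varepsilon z)/\varepsilon)\,dz$. The region $|z|>\varepsilon^{-1/4}$ contributes $o(1)$. On the remaining region, $A(x+\varepsilon z)=A(x)+o(1)$. If $|d(x)|<\rho$, the argument of $f$ is $d(x)/\varepsilon+\nabla d(x)\cdot z+O(\varepsilon^{1/2})$, and (3) follows. If $|d(x)|\ge\rho$, both sides of (3) equal $A(x)f(\infty)+o(1)$. $\square$
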